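# SU(2)-abelian Dehn surgeries without the nondegeneracy hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all SU(2)-abelian Dehn surgeries of slope $|r|<11$ on knots in $S^3$. In particular, every surgery of rational slope $|r|<5$ on a nontrivial knot has an irreducible SU(2)-representation. This is the sharp form of Kronheimer and Mrowka's theorem for $|r|\le2$. Outside a discrete set of slopes, we show that every SU(2)-abelian surgery is an instanton L-space, with no hypothesis on the Alexander polynomial. We deduce that the SU(2)-abelian slopes of all nontrivial knots together have only finitely many accumulation points in each bounded interval.

## 1. Introduction

A 3-manifold is *SU(2)-abelian* if every homomorphism from its fundamental group to SU(2) has abelian image. Kronheimer and Mrowka [KM1] proved that $S^3_r(K)$ is not SU(2)-abelian when $K$ is nontrivial and $|r|\le 2$, and asked about larger slopes. The statement fails at $r=5$ for the trefoil. Baldwin, Li, Sivek and Ye predicted that it holds for every rational $|r|<5$ [BLSY, Remark 1.3].

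### Previous results

Call $p/q$-surgery on $K$ *nondegenerate* if $\Delta_K(\zeta^2)\ne0$ for every $p$-th root of unity $\zeta$. This is automatic when $p$ is a prime power or twice one.

* Baldwin and Sivek [BS1, BS2] showed that a nondegenerate SU(2)-abelian surgery is an instanton L-space, so that $K$ is fibered and $|r|\ge 2g(K)-1$.
* Slope $4$ was settled in [BS2], slope $3$ in [BLSY], and the remaining slopes below $5$ with prime-power numerator in [FRW].
* Li and Ye used 2-torsion to settle the slopes $5$ and $11/2$ [LY2], and then the slopes below $6$ whose numerator is a prime power or twice one [LY3].
* Ghosh and Miller Eismeier [GM] proved $|r|>4\lceil g(K)/2\rceil$ in the nondegenerate case. This classifies the nondegenerate SU(2)-abelian surgeries with $|r|\le8$.
* For a *fixed* knot, Lin [Lin] and Sivek–Zentner [SZ1] constrained the set of SU(2)-abelian slopes. In particular, it has at most one accumulation point.

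Nondegeneracy matters because there is no a priori bound on the contribution of a degenerate reducible flat connection to Floer homology. As far as I know, even the slopes $15/7$ and $15/4$ were open, and no interval of slopes outside $[-2,2]$ had been settled for all knots.

### New results

Mirroring reduces everything to $r\ge0$.

**Theorem A.** *Let $K\subset S^3$ be a nontrivial knot and let $0\le r<11$ be rational. Then $S^3_r(K)$ is SU(2)-abelian if and only if*

* *$K=T_{2,3}$, and $r=6$ or $r=6+1/m$ for a nonzero integer $m$; or*
* *$K=T_{2,5}$, and $r=10$ or $r=10+1/m$ for an integer $m\neq0,1$.*

*In particular, no surgery of slope $|r|<5$ on a nontrivial knot is SU(2)-abelian.*

A third knot appears at $r=11$, since $S^3_{11}(T_{3,4})$ is a lens space.

**Theorem B.** *Let $K$ be nontrivial, and let $S^3_r(K)$ be SU(2)-abelian with $r=p/q>0$. Suppose that $r<11$, or that $p$ has a prime-power divisor at least $2r^4$. Then $S^3_r(K)$ is an instanton L-space, $K$ is fibered and strongly quasipositive, and $r>2g(K)-1$.*

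The hypothesis on $r$ excludes only finitely many slopes in each bounded interval. I do not know whether the conclusion holds for degenerate surgeries at the excluded slopes.

**Theorem C.** *For every $T$ there are a finite set $\Lambda\subset\mathbb R$ and a constant $C$ with the following property. If $|p/q|\le T$ and $S^3_{p/q}(K)$ is SU(2)-abelian for some nontrivial knot $K$, then $\operatorname{dist}(p/q,\Lambda)\le C/q$.*

Thus the conclusion of the Kronheimer–Mrowka theorem holds, for all nontrivial knots at once, at every slope outside a closed countable subset of $\mathbb R$. Torus knots show that the rate $1/q$ is optimal.

### Method

We do not study the Floer complex of $S^3_r(K)$. We compute the framed instanton homology of an auxiliary *integer* surgery using a one-parameter family of large holonomy perturbations. The min–max values of the perturbed Chern–Simons functional trace out monotone paths in a plane, one for each dimension of Floer homology.

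If $S^3_r(K)$ is SU(2)-abelian, these paths run through an explicit discrete set that depends only on $r$. We have no bound on the number of paths through a general point of this set. We do have one at points coming from roots of unity of prime-power order. We construct barriers, made of points with such bounds, that every path must cross.

The perturbations are those of Floer and Braam–Donaldson [BD], as used in [KM1, Lin]. Min–max values are borrowed from symplectic topology [Vi]. For other uses of the Chern–Simons filtration, see [Da, NST].

## 2. Preliminaries

Floer homology has complex coefficients. A rational homology sphere $Y$ has $\dim I^\#(Y)\ge|H_1(Y)|$ [Sc], and is an *instanton L-space* if equality holds. An *L-space knot* will mean a nontrivial knot with a positive instanton L-space surgery. We use three facts about an L-space knot $K$ of genus $g$.

**(F1)** [BS2, Theorem 1.15], [BS3]. The knot $K$ is fibered and strongly quasipositive, and
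$$\dim I^\#(S^3_{p/q}(K))=q(2g-1)+|p-q(2g-1)|.$$

**(F2)** [LY1, Theorem 1.9], [BS4, Theorem 1.7]. There are integers $g=n_1>\dots>n_s>0$, with $n_2=g-1$ if $g\ge2$, such that
$$\Delta_K(z)=(-1)^s+\sum_{i=1}^s(-1)^{i-1}(z^{n_i}+z^{-n_i}).$$
In particular $\Delta_K''(1)=2(n_1^2-n_2^2+\cdots)>0$.

**(F3)** [BS2], [FRW, Corollary 1.4]. If $g\le2$, then $K$ is $T_{2,3}$ or $T_{2,5}$.

**Lemma 2.1.** *Let $K$ be nontrivial and let $j\ge0$ be an integer. If $\dim I^\#(S^3_n(K))\le 2j+1$ for both $n=2j\pm1$, then $K$ is an L-space knot and $g\le j$.*

*Proof.* The $(2j+1)$-surgery is an L-space. Applying (F1) to $n=2j-1$ gives $2(2g-1)-(2j-1)\le2j+1$. ∎

From now on, $K$ is a nontrivial knot with exterior $X$, genus $g$ and Alexander polynomial $\Delta$, and **$S^3_r(K)$ is SU(2)-abelian**, where $r=p/q>0$. Write
$$r/2=P/Q\ \text{ in lowest terms},\qquad \delta=1/Q,\qquad R=r/4 .$$

Every representation $\rho:\pi_1X\to SU(2)$ is conjugate to one with
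$$\rho(\mu)=\operatorname{diag}(e^{\pi i a},e^{-\pi i a}),\qquad \rho(\lambda)=\operatorname{diag}(e^{2\pi i b},e^{-2\pi i b}),$$
where $(a,b)\in[0,1]\times\mathbb R/\mathbb Z$. Abelian representations have $b=0$. Let $\Gamma$ be the set of points $(a,b)$ arising from irreducible representations.

An abelian limit of irreducibles satisfies $\Delta(e^{2\pi i a})=0$ [Kl], and a representation with $\rho(\mu)$ central is abelian. Hence $\Gamma\subset[\varepsilon_0,1-\varepsilon_0]\times\mathbb R/\mathbb Z$ for some $\varepsilon_0>0$.

**Lemma 2.2.** *For $t\in\delta\mathbb Z$, the arc $L_t=\{b=t-ra/2\}$ is disjoint from $\Gamma$.*

*Proof.* On $L_t$, the eigenvalues of $\rho(\mu^p\lambda^q)$ are $e^{\pm2\pi iqt}$. If $p$ is even, then $Q=q$ and $\rho(\mu^p\lambda^q)=1$. If $p$ is odd, then $Q=2q$ and $\rho(\mu^p\lambda^q)=\pm1$. In that case, twisting by the character $\mu\mapsto-1$ changes the sign. So a point of $L_t\cap\Gamma$ always gives an irreducible representation of $\pi_1S^3_r(K)$. ∎

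Call an integer $k$ with $0<k<P$ a **gate** if the reduced denominator of $k/P$ is a prime power. If $k$ is a gate, so is $P-k$. A cyclotomic polynomial of prime-power order takes a prime value at $1$, whereas $\Delta(1)=1$. Therefore
$$\Delta(e^{2\pi ik/P})\ne0\quad\text{for every gate }k.$$

## 3. Paths of min–max values

Fix an odd integer $n$. Put $Z=S^3_n(K)$ and $M=Z\#T^3$. Take the $U(2)$-bundle on $M$ that is trivial on $Z$ and, on $T^3=S^1\times T^2$, is pulled back from a degree-one bundle on $T^2$. Fix a determinant connection of the same form.

We work modulo determinant-one gauge transformations. The Chern–Simons functional $CS$ takes values in $\mathbb R/\mathbb Z$. Its Floer homology $I(M)$ is relatively $\mathbb Z/8$-graded, and $\dim I(M)=2\dim I^\#(Z)$ [Sc].

There are two projectively flat connections $\vartheta_0,\vartheta_1$ on $T^3$, with holonomies $+1,-1$ along $S^1$. Both are irreducible and nondegenerate. Let $\theta$ be the trivial connection on $Z$. Normalize $CS(\theta\#\vartheta_0)=0$, and choose $\tau\in[-\frac12,\frac12]$ with $CS(\theta\#\vartheta_1)\equiv-\tau$.

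### 3.1. The perturbations

A *profile* is a function $f$ on $[0,1]$ that extends to a smooth, even, 2-periodic function. We regard it as the class function on SU(2) whose value at $\operatorname{diag}(e^{\pi ia},e^{-\pi ia})$ is $f(a)$. Fix a nonnegative 2-form $\omega$ of integral one supported in the interior of $D^2$. For a solid torus $S^1\times D^2\subset M$, set
$$H_f(\mathcal A)=\int_{D^2}f\big(\operatorname{Hol}_{S^1\times\{z\}}\mathcal A\big)\,\omega(z).$$

We use two solid tori. The first, $V_1$, is the surgery torus of $Z$, with its circles parallel to $\mu$ and with $\partial D^2=\mu^n\lambda$. The second is $V_2=S^1\times D^2\subset S^1\times T^2$. Consider
$$\mathcal F=CS+H_\varphi+H_\psi ,$$
where the profile $\varphi$ is used on $V_1$ and the profile $\psi$ on $V_2$. We always require that $|\psi'|<\frac12$ and that $\psi$ be constant near $0$ and near $1$. The purpose of $\psi$ is to bring the critical values of $\vartheta_0$ and $\vartheta_1$ together modulo $\mathbb Z$.

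We recall the description of critical points from [BD] and [KM1]. The traceless curvature vanishes outside the solid tori. Inside, it is a multiple of $\omega$ times the gradient of the class function at the holonomy. Its contraction with the circle direction is zero, so the holonomy along the circles is a parallel automorphism.

If this holonomy is central, the connection is projectively flat on the solid torus. Otherwise it is diagonal there, with circle holonomy $e^{\pm\pi ia}$ and a real flux $y$ through $D^2$. We normalize the flux so that the holonomy of the traceless part around $\partial D^2$ is $e^{\pm2\pi iy}$.

Along a family of diagonal connections of this form that are flat elsewhere, $dCS=\mp y\,da$ (compare [KK]). The critical point equation is $y=\pm f'(a)$. Reversing the orientation of $M$ does not change $\dim I(M)$. We may therefore assume that on $V_1$ these formulas read $dCS=-y\,da$ and $y=\varphi'(a)$.

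**Lemma 3.1.** *Put $\beta(a)=\varphi'(a)-na/2$, and suppose that the graph of $\beta$ misses $\Gamma$. Then all critical points of $\mathcal F$ are irreducible on $M$. The critical set is the union of sets $C(a,e)$, indexed by $e\in\{0,1\}$ and by those $a\in[0,1)$ with $\beta(a)\in\mathbb Z$. They have the following properties.*

1. *On $C(a,e)$ we have $\mathcal F\equiv\varphi(a)-na^2/4-a\beta(a)+\psi(e)-\tau e$.*
2. *$C(0,e)$ is a point. It is nondegenerate if $\beta'(0)\ne0$.*
3. *For $a>0$, $C(a,e)$ is a 2-sphere. It is Morse–Bott if $\beta'(a)\ne0$ and $\Delta(e^{2\pi ia})\ne0$.*

*Proof.* A critical point is obtained by gluing critical points on $Z$ and on $T^3$.

On $T^3$, the holonomy along $S^1$ is parallel everywhere. If it were not central, it would split the bundle into line bundles whose degrees on $T^2$ satisfy $d_1+d_2=1$ and $|d_1-d_2|/2=|\psi'(a)|<\frac12$. This is impossible, so the connection is $\vartheta_0$ or $\vartheta_1$. These remain nondegenerate, since $H_\psi$ is constant near them.

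On $Z$, the restriction to $X$ is flat and satisfies $b+na/2\equiv\varphi'(a)$. By hypothesis it is abelian, so $\beta(a)\in\mathbb Z$. Each such $a$ gives exactly one critical point on $Z$. The value $a=1$ does not occur, since $\beta(1)=-n/2$. The gluing parameter lies in SU(2) modulo the stabilizer, which is a point for $a=0$ and a sphere otherwise.

For (1), fix $m\in\mathbb Z$. Consider the diagonal connections on $Z$ that are flat on $X$ with parameter $a$ and have flux $y=m+na/2$. At $a=0$ the connection is pulled back under the collapse map $Z\to D^2/\partial D^2$, so its Chern–Simons invariant is zero. Integrating $-y\,da$ gives $CS=-ma-na^2/4$. Take $m=\beta(a)$ and add the other terms.

For (2) and (3), Mayer–Vietoris across the connected-sum sphere reduces us to the following statement: every solution $\xi$ of the linearized equation on $Z$ is an infinitesimal gauge transformation. Such a solution has $d_{\mathcal A}\xi=0$ on $X$ and $\iota_{\partial_s}d_{\mathcal A}\xi=0$ on $V_1$, where $s$ is the circle coordinate.

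The diagonal part of $\xi$ changes $a$ by a constant $\dot a$ and changes the flux by $\varphi''(a)\dot a$. Its period on $\lambda$ vanishes, so the change of flux also equals $n\dot a/2$. Thus $\beta'(a)\dot a=0$. Hence $\dot a=0$, and the diagonal part is closed. It is exact because $b_1(Z)=0$. At $a=0$ this argument applies to all three components of $\xi$, which proves (2).

For $0<a<1$, the off-diagonal line bundle has holonomy $e^{2\pi ia}\ne1$ along the circles of $V_1$. So $\nabla_s$ is invertible there, and after subtracting an exact form we may assume $\xi(\partial_s)=0$. Then $\nabla_s\xi=0$, so $\xi=0$ on $V_1$. On $X$, the twisted $H^1$ vanishes because $\Delta(e^{2\pi ia})\neq0$. A primitive of $\xi$ on $X$ is parallel on $\partial X$, hence zero there. It therefore extends by zero over $V_1$. ∎

### 3.2. Min–max values

Let $H=H_\varphi+H_\psi+H'$, where $H'$ is a small generic holonomy perturbation. For every $\varphi$, the argument on $T^3$ shows that the critical points of $\mathcal F$ are irreducible. By compactness, so are those of $CS+H$.

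The standard construction of the Floer complex and of continuation maps therefore applies, and the homology is $I(M)$; see [BD], [Do, Chapter 5] and [KM2, §3]. The terms $H_\varphi$ and $H_\psi$ need not be small. Smallness serves in that construction to exclude reducible critical points, which we have excluded directly. A trajectory with irreducible limits is itself irreducible.

Pass to the infinite cyclic cover on which $CS$ is real-valued. The Floer complex becomes $\mathbb Z$-graded and is filtered by $CS+H$. The deck transformation shifts degree by $8$ and filtration by $1$. Fix the gradings consistently for all $H$ by spectral flow.

For $0\le d\le7$ and $1\le i\le\dim I_d(M)$, let $c_{d,i}(H)$ be the least $c$ such that the degree-$d$ cycles of filtration at most $c$ span a subspace of $I_d(M)$ of dimension at least $i$. Write $\alpha=(d,i)$. There are $2\dim I^\#(Z)$ indices $\alpha$.

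**Lemma 3.2.**

1. *For $c\in\mathbb R/\mathbb Z$, the number of $\alpha$ with $c_\alpha(H)\equiv c$ is at most the number of critical points of $CS+H$ with value $c$.*
2. *$\inf(H_1-H_0)\le c_\alpha(H_1)-c_\alpha(H_0)\le\sup(H_1-H_0)$.*

*Proof.* At a given filtration level, the dimension of the subspace in the definition jumps by at most the number of degree-$d$ generators at that level. Each critical point has exactly one lift with degree in $\{0,\dots,7\}$. This proves (1).

For (2), use the continuation equation for $H_s=H_0+\chi(s)(H_1-H_0)$, where $\chi$ increases from $0$ to $1$. Along a solution,
$$\frac{d}{ds}(CS+H_s)=-\|\operatorname{grad}(CS+H_s)\|^2+\chi'(s)(H_1-H_0).$$
So the continuation map raises filtration by at most $\sup(H_1-H_0)$, up to an arbitrarily small error from the perturbation needed for transversality. It induces a degree-preserving isomorphism on homology, which gives the upper bound. Exchanging $H_0$ and $H_1$ gives the lower bound. ∎

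For $t\in\mathbb R$, put
$$\varphi_t(a)=ta-(r-n)a^2/4 .$$
Let $c_\alpha(t)$ be the limit of $c_\alpha(H)$ as $\varphi\to\varphi_t$, $\psi(a)\to\tau a$ and $H'\to0$, all uniformly. Suitable $\psi$ exist because $|\tau|\le\frac12$, and the limit exists by Lemma 3.2(2).

For $t\le t'$ we have $0\le\varphi_{t'}-\varphi_t\le t'-t$, and hence $0\le c_\alpha(t')-c_\alpha(t)\le t'-t$. So both coordinates of the **path**
$$x_\alpha(t)=\big(c_\alpha(t),\ t-R-c_\alpha(t)\big)\in\mathbb R^2$$
are nondecreasing in $t$.

### 3.3. Where the paths can go

The *time* of a point $(A,B)\in\mathbb R^2$ is $A+B+R$. Thus $x_\alpha(t)$ has time $t$. For $0\le k\le P$, put
$$v_k=(A_k,B_k)=\Big(\frac{k^2}{2PQ},\ -\frac{(P-k)^2}{2PQ}\Big).$$
This point has time $k\delta$.

A **vertex** is a point $(A,B)$ with time in $\delta\mathbb Z$ that has at least one of the following *types*:

* type $0$, if $A\in\mathbb Z$;
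* type $P$, if $B\in\mathbb Z$;
* type $k$, where $0<k<P$, if $(A,B)\in v_k+\mathbb Z^2$.

A *class* is an orbit of vertices under translation by $(1,-1)$. All vertices in a class have the same time and the same types. At time $t$, assign weights to types as follows.

| Type | Condition | Weight |
|---|---|---|
| $k$, with $0<k<P$ | $k$ is a gate | $4$ |
| $0$ | $-1<t\le1$ | $2$ |
| $P$ | $-\frac{n+1}2\le t-\frac r2<-\frac{n-1}2$ | $0$ |

In all other cases the weight is infinite.

**Proposition 3.3.** *For $t\in\delta\mathbb Z$, every $x_\alpha(t)$ is a vertex. The number of indices $\alpha$ whose path meets a given class is at most the sum of the weights of the types of that class.*

*Proof.* For small $\varepsilon>0$, choose a smooth function $\beta$, bounded independently of $\varepsilon$, with
$$\beta(a)=t-ra/2\ \text{ on }[\varepsilon,1-\varepsilon],\qquad \beta(a)=\pm a\ \text{ near }0,\qquad\beta(a)=-na/2\ \text{ near }1 .$$
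Then $\varphi(a)=\int_0^a(\beta(s)+ns/2)\,ds$ is a profile, and it tends uniformly to $\varphi_t$ as $\varepsilon\to0$. For $\varepsilon<\varepsilon_0$, the graph of $\beta$ misses $\Gamma$ by Lemma 2.2.

Apply Lemma 3.1, and let $\varepsilon\to0$ and $\psi(a)\to\tau a$. Modulo $\mathbb Z$, the critical values behave as follows.

* Those with $a\le\varepsilon$ tend to $0$.
* Those with $a\ge1-\varepsilon$ tend to $\varphi_t(1)-n/4=t-R$.
* The others have $a=k/P$ with $k\delta\equiv t\pmod 1$. They tend to $ra^2/4=A_k$.

These cases correspond to types $0$, $P$ and $k$. By Lemma 3.2(1) and compactness of the critical set, $c_\alpha(t)$ is congruent to one of these limits. So $x_\alpha(t)$ is a vertex.

If $k$ is a gate, it contributes two Morse–Bott spheres. If $-1<t\le1$, then $\beta(\varepsilon)\in(-1,1)\setminus\{0\}$, so we can choose $\beta$ to avoid $\mathbb Z$ on $(0,\varepsilon]$. Type $0$ then contributes two nondegenerate points. Under the condition in the last row of the table, $\beta(1-\varepsilon)$ and $-n/2$ lie strictly between the same two consecutive integers. We can then choose $\beta$ to avoid $\mathbb Z$ on $[1-\varepsilon,1]$, and type $P$ contributes nothing.

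Holonomy perturbations approximate all smooth functions on a compact submanifold of the irreducible configuration space. So, as in [BS1, §4], we can choose an arbitrarily small generic $H'$ that replaces each Morse–Bott sphere by two critical points. Now apply Lemma 3.2(1) to the values in a small fixed interval about the first coordinate of the class. Critical points belonging to other classes, degenerate or not, have values outside this interval. ∎

## 4. Barriers

Say that a vertex $x'$ *precedes* a vertex $x$ if $x'\le x$ in both coordinates and the time of $x'$ is $\delta$ less than that of $x$. Each vertex of a path precedes the next one.

For $0<k<P$ and $a=k/P$, put
$$G_k(s)=s(a-s/r).$$
Direct computation gives $\max_sG_k(s)=A_k$, and
$$A_k-A_{k'}=G_k(m+\delta)\qquad\text{when }k'=k-1-mQ. \tag{1}$$

Call $k$ **simple** if the following three conditions hold.

* **(s1)** $[A_k-\delta,A_k]$ contains no integer.
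* **(s2)** $[B_k-\delta,B_k]$ contains no integer.
* **(s3)** $G_k(m+\delta)\notin[0,\delta]+\mathbb Z$ for every integer $m\neq0$ with $0<k-1-mQ<P$.

Condition (s1) forces $\delta<1$ and $k\ge2$.

**Lemma 4.1.** *If $k$ is simple, then $v_{k-1}$ is the only vertex preceding $v_k$, and $v_k$ has no type other than $k$.*

*Proof.* By (s1) and (s2), no preceding vertex has type $0$ or $P$. A vertex $v_{k'}+(i,m-i)$ precedes $v_k$ exactly when $k'=k-1-mQ$ and $G_k(m+\delta)-i\in[0,\delta]$. By (s3) we have $m=0$, and then $i=0$. So every preceding vertex equals $v_{k-1}$ and has only type $k-1$.

Conditions (s1) and (s2) also show that $v_k$ has neither type $0$ nor type $P$. If it had another type $k''$, a translate of $v_{k''-1}$ would precede it. This has just been excluded. ∎

### 4.1. A barrier near a fixed time

**Proposition 4.2.** *Let $0<\kappa\le Q$ be an integer, and let $S=\{k:0<k<P,\ k\equiv\kappa \bmod Q\}$. Suppose that one of the following holds:*

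* *every $k\in S$ is a gate;*
* *for every $k\in S$ there is a gate $\gamma\le k$ such that all integers in $[\gamma,k]$ are simple.*

*Then $K$ is an L-space knot and $g<r/2+1-\kappa\delta$.*

*Proof.* Put $j=|S|$. Then $-j\le\kappa\delta-r/2<1-j$. Take $(n,t)=(2j-1,\kappa\delta)$ or $(n,t)=(2j+1,\kappa\delta-1)$. In both cases, type $0$ has weight $2$ and type $P$ has weight $0$ at time $t$. The other types at that time are the elements of $S$. Each type occurs in exactly one class.

Under the first hypothesis, Proposition 3.3 bounds the number of paths by $4j+2$.

Under the second, Lemma 4.1 shows that a path of type $k\in S$ at time $t$ has passed through the corresponding translate of $v_\gamma$. That vertex has only type $\gamma$, so there are at most four such paths. The remaining classes at time $t$ have no types other than $0$ and $P$. Again there are at most $4j+2$ paths.

Hence $\dim I^\#(S^3_{2j\pm1}(K))\le2j+1$. Lemma 2.1 gives $g\le j<r/2+1-\kappa\delta$. ∎

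### 4.2. A staircase barrier

**Proposition 4.3.** *Suppose $P,Q\ge2$, and put $J=\lfloor R\rfloor$. Suppose that for each $i=1,\dots,J$ there is a gate $\gamma_i$ such that*

* *$A_{\gamma_i-1}+\delta<i$, and*
* *every $k\ge\gamma_i$ with $A_k<i$ is simple.*

*Then $K$ is an L-space knot and $g\le2J$.*

When $r<4$ we have $J=0$. No gates are then needed, and the conclusion contradicts the nontriviality of $K$.

*Proof.* Since $Q\geq2$, the number $R$ is not an integer. Let $v_*=(A_*,0)$ be the unique vertex on the horizontal axis with $1-\delta\le A_*<1$.

Call the $\mathbb Z^2$-translates of $v_*,v_{\gamma_1},\dots,v_{\gamma_J}$ *entrances*. Call a vertex *late* if it is a translate of $v_*$, or a translate of some $v_k$ with $k\ge\gamma_i$ and $A_k<i$ for some $i$. Entrances are late, because $A_{\gamma_i}<A_{\gamma_i-1}+\delta$.

*Step 1: a vertex whose first coordinate has fractional part at least $1-\delta$ is late.*

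Such a vertex cannot have type $0$. If it has type $P$, it is a translate of $v_*$. Suppose it has type $k$ with $0<k<P$ and $i-\delta\le A_k<i$. Since $R\in\frac\delta2\mathbb Z$, we have
$$A_{P-1}=R-\delta+\frac{\delta}{2P}<J+1-\delta .$$
So $1\le i\le J$, and the first hypothesis gives $k\ge\gamma_i$. The vertex is therefore late, and $k$ is simple.

This argument and Lemma 4.1 also show that $v_*$ has only type $P$. So every late vertex has exactly one type, and that type is not $0$.

*Step 2: a function that increases only at entrances.*

For a vertex $x=(A,B)$, let $u(x)=\lfloor A\rfloor+1$ if $x$ is late, and $u(x)=\lfloor A\rfloor$ otherwise. We claim that if $x'$ precedes $x$, then $u(x)\le u(x')+1$, with equality only if $x$ is an entrance.

By Step 1, $\lfloor A\rfloor\le u(x')$. This proves the claim unless $x$ is late and is not an entrance. In that case $x$ is a translate of $v_k$, where $k$ is simple and $v_{k-1}$ is also late. By Lemma 4.1, $x'$ is the same translate of $v_{k-1}$. By (s1), $u(x)=u(x')$.

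*Step 3: the barrier.*

The involution $\iota(A,B)=(-B,-A)$ preserves the set of vertices, exchanges types $k$ and $P-k$, and reverses precedence. Call the images of entrances *exits*. Put
$$w(x)=u(x)-u(\iota x).$$
Then $w(x+(i,j))=w(x)+i+j$, and $w-(A+B)$ is bounded.

Fix an integer $s$. Every path has a step from a vertex $x'$ to a vertex $x$ with $w(x')<s\le w(x)$. In this step, $u$ increases by at most one, and it can increase only if $x$ is an entrance. Likewise $-u\circ\iota$ increases by at most one, and it can increase only if $x'$ is an exit. Whether $w$ increases by one or by two, it follows that

> $x$ is an entrance with $w(x)=s$, or $x'$ is an exit with $w(x')=s-1$.

These entrances and exits form at most $2J+2$ classes, each with a single type. At most $2J$ of the classes come from gates, and each of those has weight $4$.

The other two classes consist of translates of $v_*$ and of $\iota v_*$. We have $w(v_*)=1$ and $w(\iota v_*)=-1$. Put $\eta=A_*-(R-J)$. Since $(R-J,0)$ is a vertex with first coordinate in $(0,1)$, we have $0\le\eta<1$. The times $t_P$ and $t_0$ of these two classes, which have types $P$ and $0$, satisfy
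$$t_P-r/2=\eta+s-J-1,\qquad t_0=s+J-\eta .$$

Take $(n,s)=(4J+1,-J)$ or $(n,s)=(4J-1,1-J)$. In both cases the two weights are $0$ and $2$. So there are at most $8J+2$ paths, and $\dim I^\#(S^3_{4J\pm1}(K))\le4J+1$. Apply Lemma 2.1. ∎

## 5. Proof of Theorem B

It remains to find the gates. This is elementary.

**Lemma 5.1.** *If $r<11$ and $P$ has at least two distinct prime factors, then the hypotheses of Proposition 4.3 hold.*

*Proof.* Since $P/Q<11/2$ and $\gcd(P,Q)=1$, we have $Q\ge3$. If $Q=3$, then $P\in\{10,14\}$. It follows that $R/4+\delta<1$.

We may assume $J\in\{1,2\}$. Then $P>2Q$, so $P\ge10$.

*Criteria for simplicity.* Let $a=k/P\ge\frac12$. Then $-1<B_k-\delta<B_k<0$, which gives (s2).

Put $k'=k-1-mQ$, and suppose $0<k'<P$. If $m<0$, then $B_k<B_{k'}<0$. So no integer translate of $B_{k'}$ lies in $[B_k-\delta,B_k]$, and (s3) holds for this $m$.

For $m>0$, equation (1) shows that the values $G_k(m+\delta)$ increase with $m$ and are less than $A_k$. They exceed $\delta$, because
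$$G_k(m+\delta)=(m+\delta)\frac{k+k'}{2P}>\frac{1+\delta}4\ge\delta .$$
Also $A_k\ge P\delta/8>\delta$ and $A_k\ge G_k(2+\delta)$. Hence $k\geq P/2$ is simple in each of the following cases:

* **(I)** $A_k<1$;
* **(II)** $A_k<2$, $\ G_k(1+\delta)<1$, and $G_k(2+\delta)>1+\delta$.

*The first gate.* By (I), we need a gate $\gamma\ge P/2$ with $A_{\gamma-1}+\delta<1$. With $a=\gamma/P$,
$$A_{\gamma-1}+\delta=R\Big(a^2+\frac{2(1-a)}P+\frac1{P^2}\Big).$$

If $P$ is even, take $a=\frac12$. If $P\ge33$ is odd, it has a prime-power divisor $\ell\ge7$, and we take $a=\frac{\ell+1}{2\ell}\le\frac47$. In both cases the bracket is at most $0.36$, and $0.36R<1$.

The remaining values are $P=15$ and $P=21$, where $Q\ge4$. Take $\gamma=9$ and $\gamma=12$. Then $A_{\gamma-1}+\delta$ is at most $94/120$ and $163/168$ respectively.

*The second gate.* Now suppose $J=2$, so that $8+2\delta\le r<11$. If $A_k<2$, then $k/P<\sqrt{8/r}\le\frac12+\frac4r$. For $Q\ge5$ this gives
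$$G_k(1+\delta)<(1+\delta)\Big(\frac12+\frac{3-\delta}{8+2\delta}\Big)=\frac{7(1+\delta)}{8+2\delta}\le1. \tag{2}$$

The conditions $G_k(2+\delta)>1+\delta$ and $A_{k-1}+\delta<2$ are equivalent to $k/P>a_-$ and $k/P<a_+$ respectively, where
$$a_-=\frac{1+\delta}{2+\delta}+\frac{2+\delta}r,\qquad a_+=\frac{2\delta}r+2\sqrt{\frac{2-\delta}r}.$$
Note that $a_->\frac12$. So for $Q\ge5$, criterion (II) shows that any gate $\gamma$ with $a_-<\gamma/P<a_+$ will do.

Suppose $Q\ge7$, and put $h=(2-\delta)/r\in(\frac{13}{77},1)$. Then
$$a_-\le\tfrac8{15}+\tfrac{15}{58}<0.8,\qquad a_+>2\sqrt h>0.82,\qquad a_+-a_-=2\sqrt h-h-\tfrac{1+\delta}{2+\delta}>0.119>\tfrac19 .$$
If $P$ has a prime-power divisor $\ell\ge9$, the interval $(a_-,a_+)$ contains a multiple of $1/\ell$. If $5\mid P$, use $\gamma/P=\frac45$.

Otherwise $P$ divides $168$. The conditions $4<P/Q<11/2$ and $\gcd(P,Q)=1$ then force $P\in\{56,84,168\}$ and $Q\ge11$. If $r\le10$, use $\frac67$, since $a_+>2\sqrt{21/110}>\frac67$. If $r>10$, use $\frac34$, since $a_-<\frac{12}{23}+\frac{23}{110}<\frac34$.

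For $Q\le6$ there are six cases.

| $(P,Q)$ | $\gamma$ | $\gamma/P$ | upper bound for $a_-$ | $A_{\gamma-1}+\delta$ |
|---|---|---|---|---|
| $(14,3)$ | 12 | $6/7$ | $0.83$ | $149/84$ |
| $(21,4)$ | 18 | $6/7$ | $0.77$ | $331/168$ |
| $(21,5)$ | 18 | $6/7$ | $0.81$ | $331/210$ |
| $(22,5)$ | 18 | $9/11$ | $0.80$ | $333/220$ |
| $(24,5)$ | 21 | $7/8$ | $0.78$ | $448/240$ |
| $(26,5)$ | 22 | $11/13$ | $0.76$ | $493/260$ |

In the first two rows (2) does not apply. There $\gamma$ is the only $k\ge\gamma$ with $A_k<2$, and $G_\gamma(1+\delta)$ equals $20/21$ and $155/168$ respectively. So (II) holds in every case. ∎

**Lemma 5.2.** *If $r\ge11$ and $P$ has a prime-power divisor $\ell\ge r^4$, then the second hypothesis of Proposition 4.2 holds for some $\kappa\in(Q/2,Q]$.*

*Proof.* We have $Q=2P/r\ge2r^3$. We cover the non-simple integers $k\in(0,P)$ by intervals.

If (s1) fails, then $k^2\in[2PQi,\,2PQi+2P]$ for an integer $0\le i\le R$. For $i=0$ this confines $k$ to an interval of length $\sqrt{2P}$. For $i\ge1$ the length is at most $\sqrt r$.

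If (s2) fails, then $(P-k)^2\in[2PQi-2P,\,2PQi]$ for an integer $1\le i\le R+1$. Each $i$ gives an interval of length at most $\sqrt r$.

In (s3) we have $0<|m|<r/2$. The function $k\mapsto G_k(m+\delta)$ is affine with slope $(m+\delta)/P$. So each $m$ gives at most $|m|+1$ intervals, each of length at most $P\delta/(1-\delta)\le r$.

In total there are at most $r^2/4+2r+2\le r^2/2$ intervals. Extend each of them to the right by $P/\ell$. The number of integers now covered is at most
$$\sqrt{rQ}+\frac{r^2}2\Big(r+1+\frac P\ell\Big)\le Q\Big(\frac1{\sqrt2\,r}+\frac3{11}+\frac1{4r}\Big)<\frac Q2 .$$
So some integer $\kappa\in(Q/2,Q]$ is congruent modulo $Q$ to none of them.

Let $0<k<P$ with $k\equiv\kappa$. All positive integers in $(k-P/\ell,k]$ are simple. Since $1$ is not simple, every integer in this interval is positive. One of them is a multiple of $P/\ell$, and hence a gate. ∎

*Proof of Theorem B.* There are three cases. In each, the cited proposition shows that $K$ is an L-space knot.

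* **(a)** If $P$ is $1$ or a prime power, Proposition 4.2 with $\kappa=Q$ gives $2g<r$.
* **(b)** If $r<11$ and we are not in case (a), Lemma 5.1 and Proposition 4.3 give $2g\le4\lfloor r/4\rfloor<r$.
* **(c)** If $r\ge11$, then $P\in\{p,p/2\}$ has a prime-power divisor at least $r^4$. Lemma 5.2 and Proposition 4.2 give $2g-1<r$.

The remaining assertions follow from (F1). ∎

## 6. Proofs of Theorems A and C

### 6.1. A signed count

Let $\sigma(a)$ be the Tristram–Levine signature of $K$ at $e^{2\pi ia}$. Let $N(a)$ be the number of roots $e^{2\pi ix}$ of $\Delta$ with $0<x\le\min(a,1-a)$, counted with multiplicity. Away from the roots, $|\sigma(a)|\le2N(a)$. A *root point* is a point $(a,0)$ with $\Delta(e^{2\pi ia})=0$.

We use the following results of Herald [He1, He2]. After a small generic holonomy perturbation in $X$, the irreducible flat moduli space is an oriented 1-manifold. Its image is a 1-chain $\Gamma'$ in $[0,1]\times\mathbb R/\mathbb Z$, lying arbitrarily close to the union of $\Gamma$ and the root points. Its boundary lies arbitrarily close to the root points. Moreover:

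* For $a$ away from the roots, the intersection number of $\Gamma'$ with the circle $W_a=\{a\}\times\mathbb R/\mathbb Z$ is $\pm\sigma(a)/2$. The sign is independent of $a$.
* The intersection number of $\Gamma'$ with the arc $E=\{b=-a/2\}$ is, up to sign, twice the Casson invariant of $S^3_1(K)$ (see also [Ta]). By Casson's surgery formula, this is $\pm\Delta''(1)$.

**Lemma 6.1.** *Let the sums below run over $0<k<P$ in a fixed residue class modulo $Q$.*

1. *If $\Delta(e^{2\pi ik/P})\neq0$ for all these $k$, then $\sum\sigma(k/P)=\pm2\Delta''(1)$. The sign is independent of the residue class.*
2. *If none of the numbers $e^{2\pi ik/P}$ is a multiple root of $\Delta$, then $|\Delta''(1)|\le\sum N(k/P)$.*

*Proof.* Let $L$ be an arc from $a=0$ to $a=1$ that avoids the root points. Suppose its interior meets $b=0$ only by crossing downward at $a_1,\dots,a_j$. Orient each $W_a$ upward.

Close $\Gamma'$ up to a cycle by adding a chain that runs along $b=0$ between small neighborhoods of the root points. The relative cycle $L-E+\sum W_{a_i}$ has intersection number zero with every closed cycle in the annulus. It also has intersection number zero with the added chain, because its crossings with $b=0$ cancel. Therefore
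$$\Gamma'\cdot L=\Gamma'\cdot E-\sum_i\Gamma'\cdot W_{a_i}. \tag{3}$$

For the residue class $\kappa$, take $L=L_{\kappa\delta}$. It crosses $b=0$ at the points $k/P$. In case (1), it misses $\Gamma$ by Lemma 2.2 and misses the root points by hypothesis. So it misses $\Gamma'$ for a small perturbation, and (3) gives the result.

In case (2), $L$ may pass through a root point coming from a simple root. Near the corresponding abelian character, the irreducible SU(2)-characters form a single half-open arc [HPS]. No irreducible representation maps to the root point itself, since it lies on $L$. By compactness, the part of $\Gamma$ near that point comes from this arc. The arc misses $L$, so it lies on one side of $L$.

Push $L$ slightly to the other side at each such point, and apply (3). The result follows because $N(a)\le N(k/P)$ for $a$ near $k/P$. ∎

### 6.2. Proof of Theorem C

By mirroring, assume $r>0$. We may discard finitely many slopes by adding them to $\Lambda$. By Theorem B, we may therefore assume that $K$ is an L-space knot with $2g-1<T$.

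By (F2), there are finitely many possibilities for $\Delta$. The integer-valued function $\sigma$ is bounded by $2g$ and jumps only at roots of $\Delta$. So there are also finitely many possibilities for $\bar\sigma=\big|\int_0^1\sigma(a)\,da\big|$.

Lemma 6.1(1) applies to all but at most $2g$ residue classes, and each class has at most $T/2+1$ elements. Summing over the classes gives
$$P\bar\sigma=\Big|\sum_{k=1}^{P-1}\sigma(k/P)\Big|+O_T(1)=2Q\Delta''(1)+O_T(1).$$

Recall that $\Delta''(1)>0$. If $\bar\sigma=0$, then $Q$ is bounded, which leaves finitely many slopes. Otherwise
$$r=\frac{4\Delta''(1)}{\bar\sigma}+O_T(1/q),$$
and the first term takes only finitely many values. ∎

### 6.3. Proof of Theorem A

The case $r=0$ is in [KM1], so let $0<r<11$. By cases (a) and (b) in the proof of Theorem B, $K$ is an L-space knot with $g\le5$. If $g=5$, then $r>10$ and $P$ is a prime power. We exclude $g=3,4,5$, describing $\Delta$ by its exponents $(n_1,\dots,n_s)$ in (F2).

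**Genus 3 and 4.** Let $\Sigma=\sum(1-2x)$, summed over the roots $e^{2\pi ix}$ of $\Delta$ with $0<x<\frac12$. Write $\Phi_d$ for the $d$-th cyclotomic polynomial. There are six possibilities.

| Exponents | $\Delta$, up to a unit | $\Delta''(1)$ | $\Sigma$ |
|---|---|---|---|
| $(3,2)$ | $\Phi_6\Phi_{12}$ | 10 | $5/3$ |
| $(3,2,1)$ | $\Phi_{14}$ | 12 | $12/7$ |
| $(4,3)$ | $\Phi_{10}\Phi_{12}$ | 14 | $11/5$ |
| $(4,3,1)$ | $\Phi_{15}$ | 16 | $32/15$ |
| $(4,3,2,1)$ | $\Phi_6\Phi_{18}$ | 20 | $20/9$ |
| $(4,3,2)$ | not needed | 22 | not needed |

In no row is a root of unity a multiple root. For the last row, such a root would have order $6$, $10$ or $12$ for degree reasons. But $\Delta(e^{\pi i/3})=-1$, and $\Delta$ is neither $\Phi_{10}^2$ nor $\Phi_{12}^2$.

Summing Lemma 6.1(2) over all residue classes gives
$$Q\Delta''(1)\le\sum_{k=1}^{P-1}N(k/P)\le\min\{g(P-1),\ P\Sigma+g\}.$$
Since $2P\le11Q-1$, the first bound excludes the last row. The second bound gives
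$$Q\big(\Delta''(1)-\tfrac{11}2\Sigma\big)\le g-\tfrac12\Sigma .$$
This leaves only $(3,2)$ and $(4,3)$, and in both cases it forces $Q\le2$. So $r$ is an integer and $r\le10$.

Now use the residue class $0$. It has at most four points $k/P$, spaced $2/r\ge\frac15$ apart. Both remaining polynomials have the root $x=\frac5{12}$, so $N=g$ only on $[\frac5{12},\frac7{12}]$. This interval contains at most one of the points. Hence $\Delta''(1)\le4g-3$. But $\Delta''(1)=4g-2$ in both cases, a contradiction.

**Genus 5.** Here $10<r<11$ and every $k$ is a gate. The residue class $0$ gives the five points $2m/r$ with $1\le m\le5$. So
$$\Delta''(1)\le N(\tfrac1{11})+N(\tfrac15)+N(\tfrac3{11})+10\le25. \tag{4}$$
Of the eight polynomials allowed by (F2), three have $\Delta''(1)\le25$. In the variable $y=z+z^{-1}$ they are as follows.

| Exponents | $\Delta$ | $\Delta''(1)$ |
|---|---|---|
| $(5,4)$ | $y^5-y^4-5y^3+4y^2+5y-1$ | 18 |
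| $(5,4,1)$ | $y^5-y^4-5y^3+4y^2+6y-3$ | 20 |
| $(5,4,2,1)$ | $y^5-y^4-5y^3+5y^2+4y-3$ | 24 |

Each has signs $-,+,-,+$ at $y=-\infty,-\frac32,-\frac12,\frac35$. So each has two roots below $-\frac12$ and a third below $\frac35$. Since $2\cos\frac{2\pi}5>\frac35$ and $2\cos\frac{6\pi}{11}>-\frac12$, we get
$$N(\tfrac1{11})\le N(\tfrac15)\le2,\qquad N(\tfrac3{11})\le3 .$$
Then (4) gives $\Delta''(1)\le17$, a contradiction.

**Conclusion.** We have shown $g\le2$. By (F3), $K=T_{2,d}$ with $d\in\{3,5\}$. Put $D=|p-2dq|$. By Moser [Mo], there are three cases.

* If $D=0$, the fundamental group of the surgery is $\mathbb Z/2*\mathbb Z/d$. The surgery is SU(2)-abelian, because the only element of order two in SU(2) is central.
* If $D=1$, the surgery is a lens space, and so is SU(2)-abelian.
* If $D\ge2$, the surgery is Seifert fibered over $S^2(2,d,D)$. An SU(2)-abelian Seifert manifold over $S^2$ with three singular fibers has base $S^2(2,4,4)$ or $S^2(3,3,3)$ [SZ2, Theorem 1.2]. So this surgery is not SU(2)-abelian.

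The slopes below $11$ with $D\le1$ are exactly those listed in Theorem A. ∎
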